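\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\KK}{\mathbb K}
\newcommand{\Hyp}{\mathbb H}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\nn}{\mathbf n}
\newcommand{\ee}{\mathbf e}
\newcommand{\ww}{\mathbf w}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde O}
\newcommand{\step}[1]{\medskip\noindent{\em #1}}

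\title[Counting beyond the exponent $4/3$]{Counting discrete lattice orbits in the plane beyond the exponent $4/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Y\subset\R^2$ be a discrete orbit of a non-uniform lattice $\Gamma\subset\SL_2(\R)$. By work of Selberg and Good, the number of points of $Y$ in a disc of radius $R$ is determined by the poles of an Eisenstein series, up to an error $O(R^{4/3})$. Burrin, Nevo, R\"uhr and Weiss asked whether this is optimal, and noted that no better bound was known for any non-arithmetic lattice. We prove the error estimate
$$O\big(R^{\frac43-\eta}\big),\qquad \eta>0,$$
for every centered ellipse, every sector and every piecewise $C^2$ star shape, provided $\Gamma$ is defined over the integers of a number field and the growth exponents of its nontrivial Galois conjugates add up to less than $5/31$. This covers all non-uniform arithmetic lattices, congruence or not, and hence all square-tiled surfaces. It also covers infinitely many commensurability classes of non-arithmetic lattices, namely the Veech groups of McMullen's Prym surfaces in genus four. One of these is the $(3,5,\infty)$ triangle group.
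\end{abstract}

\maketitle

\section{Introduction}

In the Gauss circle problem, smoothing the boundary of the disc and applying Poisson summation gives an error $O(R^{2/3})$. Van der Corput lowered this exponent by finding cancellation among the dual frequencies. For counting problems governed by a lattice in $G=\SL_2(\R)$, the first step has a well-known counterpart in the spectral theory of automorphic forms. The second step is poorly understood, because too little is known about the spectrum to exhibit cancellation. In this paper we carry out the second step, for a class of lattices, in the problem of counting a discrete orbit in the plane.

Interest in this problem comes largely from translation surfaces. Veech \cite{V89} proved that if the stabilizer of a translation surface is a lattice $\Gamma$, then the holonomy vectors of its saddle connections form finitely many discrete $\Gamma$-orbits, and he used Eisenstein series to count them asymptotically. In \cite[Remark 1.12]{V92} he recorded Sarnak's observation that results of Selberg and Good \cite{Go} supply an error term. Burrin, Nevo, R\"uhr and Weiss gave a short proof.

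\begin{theorem}[{\cite[Theorem 4.1]{BNRW}}]\label{thm:old}
Let $Y$ be a discrete orbit of a non-uniform lattice in $G$, and let $s_0=1>s_1>\cdots$ be the finitely many poles in $(\frac12,1]$ of the associated Eisenstein series. There are constants $c_i$ such that
$$|Y\cap B(0,R)|=\sum_i c_iR^{2s_i}+O(R^{4/3}).$$
\end{theorem}

For congruence groups the error is $o(R)$, since the orbit is described by congruence and coprimality conditions (see \cite{BF}). In \cite[\S2]{BNRW} it is asked whether $4/3$ is optimal in general, and it is pointed out that no non-arithmetic lattice was known to satisfy a better bound. To our knowledge this is still the case for every explicitly given non-arithmetic lattice, and also for general subgroups of finite index in $\SL_2(\Z)$. The following is a special case of our results.

\begin{theorem}\label{thm:sample}
Let $\Gamma\subset G$ be the preimage of a $(3,5,\infty)$ triangle group, which is a non-arithmetic lattice. There is $\eta>0$ such that every discrete orbit $Y$ of $\Gamma$ satisfies
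$$|Y\cap B(0,R)|=c_YR^2+O\big(R^{\frac43-\eta}\big).$$
\end{theorem}

The general result is Theorem \ref{thm:main}. It does not cover all lattices. In particular, the question remains open for Veech's double pentagon.

In \S\ref{sec:statements} we state the results, outline the method and discuss related work. In \S\ref{sec:eis} we collect what we need about discrete orbits and Eisenstein series. The main new estimate, a bound for an exponential sum over pairs of lines, is proved in \S\ref{sec:sum}; no lattice appears in that section. In \S\ref{sec:proof} we deduce the counting theorem. The appendix verifies its hypothesis for Prym surfaces.

\section{Definitions and statement of results}\label{sec:statements}

\subsection{Orbits and star shapes}
We write $e(x)=e^{2\pi ix}$ and $\nn(\theta)=(\cos\theta,\sin\theta)$. Rotation by $\theta$ is denoted by $k_\theta$, the argument of $u\in\R^2\smallsetminus\{0\}$ by $\theta_u$, the standard basis by $\ee_1,\ee_2$, and the operator norm by $\|\cdot\|$.

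Throughout, $\Gamma\subset G$ is a non-uniform lattice containing $-\mathrm{Id}$, and $Y$ is a discrete orbit of $\Gamma$ in $\R^2\smallsetminus\{0\}$. Equivalently, $Y$ is the orbit of a vector fixed by a nontrivial unipotent element of $\Gamma$. The numbers $s_i$ are as in Theorem \ref{thm:old}.

\begin{definition}
A {\em piecewise $C^2$ star shape} is a finite union, with disjoint interiors, of sets
\begin{equation}\label{eq:shape}
\{r\nn(\theta):\theta\in I,\ 0\le r\le\rho(\theta)\},
\end{equation}
where $I$ is a closed arc and $\rho$ is a positive $C^2$ function on the circle.
\end{definition}

This class is invariant under $\GL_2(\R)$. It contains the sectors and smooth star shapes of \cite{BNRW}, as well as all convex polygons containing the origin.

\subsection{Growth of Galois conjugates}
Let $\KK\subset\R$ be a number field with ring of integers $\cO$, and let $\Gamma'\subset\SL_2(\cO)$ be a lattice in $G$. For an embedding $\tau:\KK\to\mathbb C$, let $\lambda_\tau$ be the infimum of those $\lambda\ge0$ for which there is $c>0$ with
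\begin{equation}\label{eq:lambda}
|\{\gamma\in\Gamma':\|\gamma\|\le R,\ \|\gamma^\tau\|>R^\lambda\}|\ll R^{2-c}.
\end{equation}
In the appendix we bound $\lambda_\tau$ by a Lyapunov exponent.

\begin{definition}
The {\em conjugate exponent} $\lambda(\Gamma)$ is the infimum of $\sum_{\tau\ne\mathrm{id}}\lambda_\tau$ over all $\KK$ and $\Gamma'$ as above such that $\Gamma'$ is conjugate in $\GL_2(\R)$ to a subgroup of finite index in $\Gamma$. If there are none we set $\lambda(\Gamma)=\infty$.
\end{definition}

If $\Gamma$ is arithmetic we can take $\KK=\Q$, so $\lambda(\Gamma)=0$.

\begin{theorem}\label{thm:main}
Suppose $\lambda(\Gamma)<\frac5{31}$. Then there is $\eta>0$ such that for every discrete orbit $Y$ and every piecewise $C^2$ star shape $S$ there are constants $c_i=c_i(Y,S)$ with
$$|Y\cap R\cdot S|=\sum_ic_iR^{2s_i}+O_{Y,S}\big(R^{\frac43-\eta}\big)\qquad(R\ge1).$$
For arithmetic $\Gamma$ one can take $\eta$ to be an absolute constant.
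\end{theorem}

The constant $c_0$ is the usual quadratic growth constant, proportional to the area of $S$. The value of $\eta$ given by the proof is small and we have not computed it.

For every non-square discriminant $D\ge5$, McMullen \cite{Mc} constructed a Teichm\"uller curve $W_D(6)$, generated by Prym eigenforms of genus four with a single zero. Its Veech group has trace field $\Q(\sqrt D)$. These groups are therefore non-arithmetic and fall into infinitely many commensurability classes. M\"oller \cite{Mo} showed that the Galois conjugate representation has Lyapunov exponent $\frac17$, and we deduce in the appendix that $\lambda(\Gamma)\le\frac17<\frac5{31}$. Together with Veech's description of holonomy vectors, this gives:

\begin{corollary}\label{cor:veech}
Consider a translation surface which lies in the $\GL_2(\R)$-orbit of a square-tiled surface, or generates one of the curves $W_D(6)$. Then the number of its saddle connections with holonomy in $R\cdot S$ is a finite sum of terms $c_iR^{2s_i}$, up to an error $O(R^{\frac43-\eta})$. The same holds for cylinders.
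\end{corollary}

The curve $W_5(6)$ is uniformized by the $(3,5,\infty)$ triangle group \cite[Table 1]{TZ}. This is also the Veech group of Ward's billiard in the triangle with angles $\frac\pi{10},\frac\pi5,\frac{7\pi}{10}$ \cite{Wa}. Triangle groups have trivial residual spectrum (see \cite[\S2.1]{BNRW}), so Theorem \ref{thm:sample} follows.

\subsection{The method}
Put $T=R^{2/3}$. The task is to find cancellation in a sum over the points of $Y$ in a shell of width $R/T$, with a weight of mean zero across the shell. We cut the shell into narrow sectors and pull each one back by an element of $\Gamma$. After rescaling, the sum becomes $\sum_{p\in P}F(p)$. Here $P$ is a smaller piece of $Y$, the function $F$ is a sum of oscillating strips of width $1/T$ around a family $L$ of lines, and $|P||L|$ is about $T^3$. The Cauchy--Schwarz inequality recovers the exponent $4/3$. To do better, we must show that the $L^2$ mass of $F$ does not concentrate near $P$.

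If $|P|$ is slightly smaller than $T^{2/(1+\lambda)}$, where $\lambda=\lambda(\Gamma)$, then most of $P$ lies very close to a square grid whose mesh is slightly larger than $1/T$. So it suffices to show that $|F|^2$ has small Fourier transform at the frequencies of this grid. That Fourier transform is an exponential sum over the intersection points of the lines. We can bound it when $|L|$ is about $T^{1+\nu}$ with $\nu<\frac5{18}$, and the relation $\nu=2\lambda/(1+\lambda)$ produces the number $\frac5{31}$.

\subsection{Relation to earlier work}
For lattices with trivial residual spectrum, \cite{BNRW} gives the exponent $8/5$ for sectors and $12/7+\eps$ for smooth star shapes. Much more is known after averaging. Following Burrin and Fairchild \cite{BF}, Kelmer and Yu \cite{KY} obtain the exponent $1+\eps$ for $gY$, for almost every $g\in G$, again when the residual spectrum is trivial. Such results give no information about a particular $g$.

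The situation is similar for Selberg's exponent $2/3$ in the hyperbolic circle problem, which is the analogue of our $4/3$. See \cite{CD,Vo} for results valid almost everywhere, and \cite{CCLR} for a logarithmic saving at Heegner points of the modular group.

Several of our tools are borrowed. Proposition \ref{prop:sob} is proved by the relative trace argument of Bernstein and Reznikov \cite{BR}. The $L^2$ estimates for strips go back to C\'ordoba \cite{Co} and to the high--low method in incidence geometry \cite{GSW}. The use of traces in Lemma \ref{lem:grid} is familiar from the theory of Pisot numbers and model sets \cite{Me}. The reduction of an exponential sum to a spacing problem follows Bombieri and Iwaniec \cite{BI}, and the use of the nonlinear self-similarity of a Fuchsian group to obtain cancellation is in the spirit of Bourgain and Dyatlov \cite{BD}.

\medskip
{\em Notation.} Implied constants may depend on $\Gamma$, $Y$, $S$, on fixed cutoff functions and on the small exponents chosen below. When a parameter $H\ge2$ has been specified, $A\lessapprox B$ means $|A|\ll H^CB$ for an absolute constant $C$, and $A\approx B$ means $A\lessapprox B\lessapprox A$. The value of $C$ may change from line to line.

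\section{Discrete orbits and Eisenstein series}\label{sec:eis}

\subsection{Elementary counting}
We use three standard facts. Proportional vectors of $Y$ differ at most by a sign, and non-proportional ones satisfy $|\det(u,u')|\gg1$; hence a sector of radius $R$ and angle $\alpha$ contains $O(1+\alpha R^2)$ points of $Y$. There are $O(R^2)$ elements $\gamma\in\Gamma$ with $\|\gamma\|\le R$. Finally, if $Y=\Gamma u_0$, then reduction modulo the stabilizer of $u_0$ shows that each $u\in Y$ equals $\gamma u_0$ for some $\gamma$ with $\|\gamma\|\ll|u|$.

The next estimate is due to Burrin and Fairchild \cite{BF}. We include a proof of the uniform version we need.

\begin{lemma}\label{lem:pairs}
For $0<r\le1\le R$ there are $O(1+R^2r^2)$ pairs $u\ne u'$ in $Y$ with $|u|\le R$ and $|u-u'|\le r$.
\end{lemma}

\begin{proof}
Pairs with $u'=-u$ contribute $O(1)$. The others satisfy $1\ll|\det(u,u')|\le Rr$. Every $\Gamma$-orbit of non-proportional pairs has a representative $(u_0,u)$ with $|u|\ll|\det(u_0,u)|$. So there are $O(D^2)$ orbits with $|\det|\le D$.

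Fix a pair $(u,u')$ with $|\det(u,u')|=D$. The set
$$\{g\in G:|gu|\le2R,\ |g(u-u')|\le2r\}$$
has Haar measure $O(Rr/D)$. Indeed, by right invariance we may take $u=\sqrt{DR/r}\,\ee_1$ and $u-u'=\pm\sqrt{Dr/R}\,\ee_2$, and then $\|g\|^2\ll Rr/D$ on this set. If $\mathcal U$ is a small neighborhood of the identity, the set contains the disjoint translates $\mathcal U\gamma$ for all $\gamma$ such that $(\gamma u,\gamma u')$ is counted. Thus the orbit contributes $O(Rr/D)$ pairs. Now sum over dyadic $D\le Rr$.
\end{proof}

The hypothesis on $\lambda(\Gamma)$ will be used only through the following lemma.

\begin{lemma}\label{lem:grid}
Let $Y'$ be a discrete orbit of a lattice $\Gamma'\subset\SL_2(\cO)$, and let $\lambda'>\sum_{\tau\ne\mathrm{id}}\lambda_\tau$. There is $c=c(\Gamma',\lambda')>0$ with the following property. For all $X\ge1$ and $Q\ge X^{\lambda'}$ there is a real number $q\asymp Q$ such that
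$$\operatorname{dist}(qu,\Z^2)\ll X^{-c}$$
for all but $O(X^{2-c})$ of the points $u\in Y'\cap B(0,X)$. If $\KK=\Q$ we can take $c=1$.
\end{lemma}

\begin{proof}
A vector fixed by a nontrivial unipotent element of $\SL_2(\KK)$ is proportional to a vector in $\cO^2$. After a dilation we may thus assume $Y'\subset\cO^2$. If $\KK=\Q$, take $q=\lceil Q\rceil$.

Otherwise choose $c_1>0$ with $\sum_{\tau\neq\mathrm{id}}(\lambda_\tau+2c_1)\le\lambda'$. By \eqref{eq:lambda} there is $c\in(0,c_1]$ such that, with $O(X^{2-c})$ exceptions, our points satisfy $|u^\tau|\ll X^{\lambda_\tau+c_1}$ for all $\tau\ne\mathrm{id}$. Choose numbers $B_\tau=B_{\bar\tau}\ge X^{\lambda_\tau+2c_1}$, for $\tau\ne\mathrm{id}$, whose product is $Q$. Minkowski's theorem gives $q\in\cO$ with $0<q\ll Q$ and $|q^\tau|\le1/B_\tau$. Since the norm of $q$ is a nonzero integer, $q\ge Q$. Finally,
$$qu=\operatorname{Tr}_{\KK/\Q}(qu)-\sum_{\tau\ne\mathrm{id}}q^\tau u^\tau\in\Z^2+O(X^{-c_1}).\qedhere$$
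\end{proof}

\subsection{The $\Theta$-transform and the main terms}
For $f$ with compact support in $\R^2\smallsetminus\{0\}$, put
$$\Theta_f(g\Gamma)=\sum_{u\in Y}f(gu),\qquad \tilde f(s,\theta)=\int_0^\infty f(r\nn(\theta))\,r^{2s-1}dr.$$
We need the following form of the spectral decomposition of incomplete Eisenstein series. See \cite[Chapters 6--7]{Ku}, and \cite[\S2]{KY} for the inner product formula in all weights.

\begin{theorem}[Selberg]\label{thm:selberg}
Let $\Pi_i$ be the orthogonal projection of $L^2(G/\Gamma)$ onto the closed $G$-invariant subspace generated by the residues of the Eisenstein series at $s_i$. For $f\in C_c^\infty(\R^2\smallsetminus\{0\})$, the function $\Pi_i\Theta_f$ depends only on $\tilde f(s_i,\cdot)$, and
$$\Big\|\Theta_f-\sum_i\Pi_i\Theta_f\Big\|_{L^2(G/\Gamma)}\ll\|f\|_{L^2(\R^2)}.$$
\end{theorem}

Derivatives of $\Theta_f$ along $G$ are again $\Theta$-transforms, and they commute with $\Pi_i$. So $\Pi_i\Theta_f$ is smooth. Let $\cM_i(f)$ be its value at the identity coset. By the Sobolev inequality, $\cM_i(f)\ll\|f\|_{C^2}$ for $f$ supported in a fixed annulus. Hence there are distributions $\mu_i$ on the circle with
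\begin{equation}\label{eq:mu}
\cM_i(f)=\mu_i\big(\tilde f(s_i,\cdot)\big),\qquad \mu_i(h)\ll\|h\|_{C^2}.
\end{equation}
This defines $\cM_i(f)$ for all $f\in C^2_c(\R^2\smallsetminus\{0\})$. The {\em error functional} is
$$\cE(f)=\sum_{u\in Y}f(u)-\sum_i\cM_i(f).$$
Since $\Pi_i$ commutes with $G$, we have
\begin{equation}\label{eq:E}
\cE(f\circ\gamma)=\cE(f)\quad(\gamma\in\Gamma),\qquad\int_{G/\Gamma}|\cE(f\circ g)|^2dg\ll\|f\|_2^2.
\end{equation}

\subsection{A pointwise bound}
For $1\le T\le N$ define, in polar coordinates,
$$\|f\|_{T,N}=\sum_{i+j\le2}T^{-i}N^{-j}\big\|(r\partial_r)^i\partial_\theta^jf\big\|_{L^2(\R^2)}.$$

\begin{proposition}\label{prop:sob}
If $f$ is $C^2$ and supported in $\{R\le|u|\le HR\}$, where $R>0$ and $H\ge2$, then
$$\cE(f)\ll(TN)^{1/2}\,\|f\|_{T,N}\log H.$$
\end{proposition}

\begin{proof}
By approximation and a radial partition of unity, we may assume that $f$ is smooth and $H=2$. Let $\mathcal U\subset\{\|g\|\le2\}$ be a neighborhood of the identity which injects into $G/\Gamma$. In the coordinates $y=\log(r/R)$ and $\theta$, each $g\in\mathcal U$ acts by a map of the form $(y,\theta)\mapsto(y+\alpha(\theta),\beta(\theta))$ with uniformly bounded derivatives. Since $T\le N$, this gives $\|f\circ g^{-1}\|_{T,N}\ll\|f\|_{T,N}$.

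Fix $\zeta\in C_c^\infty(-\pi,\pi)$ equal to $1$ on $[-2,2]$, and put $f_{j,k}=\zeta(y)e^{i(jy+k\theta)}$ and $\varpi_{j,k}=1+(j/T)^2+(k/N)^2$. Expanding in a Fourier series,
$$f\circ g^{-1}=\sum_{j,k\in\Z}c_{j,k}(g)f_{j,k},\qquad\sum_{j,k}\varpi_{j,k}^2|c_{j,k}(g)|^2\ll R^{-2}\|f\|^2_{T,N}.$$
Hence for every $g\in\mathcal U$,
$$|\cE(f)|^2\ll R^{-2}\|f\|_{T,N}^2\sum_{j,k}\varpi_{j,k}^{-2}\,|\cE(f_{j,k}\circ g)|^2.$$
Integrate over $\mathcal U$, and use \eqref{eq:E}, $\|f_{j,k}\|_2\ll R$ and $\sum\varpi_{j,k}^{-2}\ll TN$.
\end{proof}

For a function adapted to a shell of width $R/T$ we have $\|f\|_{T,T}\ll RT^{-1/2}$, and so $\cE(f)\ll RT^{1/2}$. Balancing this against the area $R^2/T$ of the shell gives the exponent $4/3$. Our aim is to improve the bound $RT^{1/2}$.

\section{An exponential sum over pairs of lines}\label{sec:sum}

\subsection{Configurations}
Fix $\nu\in(\frac14,\frac5{18})$. For large $T$ put
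\begin{equation}\label{eq:par}
K=T^\nu,\quad M=T^{1/18},\quad N=\frac T{KM},\quad\sigma=\frac1{\lceil T^\eps\rceil},\quad n=\sigma^3K,
\end{equation}
and let $H=T^{\eps'}$. All statements in this section are made for $\eps$ small enough in terms of $\nu$, and $\eps'$ small enough in terms of $\eps$. Note that
\begin{equation}\label{eq:room}
K^3M^2\le T^{17/18},\qquad M/K\le T^{-1/6}.
\end{equation}
We also need a coarser notation: $A\lesssim B$ and $A=\tO(B)$ both mean $|A|\ll\sigma^{-C}B$, and $A\sim B$ means $A\lesssim B\lesssim A$.

For $w\in\R^2$ and an angle $\phi$ with $\langle w,\nn(\phi)\rangle\neq0$, set
$$z_w(\phi)=\frac1{\langle w,\nn(\phi)\rangle},\qquad t_w(\phi)=\frac{\langle w,\nn'(\phi)\rangle}{\langle w,\nn(\phi)\rangle}.$$
Then
\begin{equation}\label{eq:ode}
z_w'=-z_wt_w,\qquad t_w'=-1-t_w^2,\qquad t_{w'}-t_w=\det(w,w')\,z_wz_{w'}.
\end{equation}

\begin{definition}\label{def:conf}
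An {\em $H$-configuration} consists of a finite family $W$ of vectors (repetitions allowed), a finite family of triples $(a_v,\phi_v,\kappa_v)_{v\in V}$, and a set $L\subset V\times W$, such that:
\begin{itemize}
\item[\bf(W)] $|W|\le HnKM$, and $H^{-1}\le|w|\le H$ for $w\in W$. A polar rectangle of angular width $1/(\sigma KM)$ and radial width $1/(\sigma K)$ contains at most $H$ members of $W$.
\item[\bf(V)] $|a_v|\le1$ and $H^{-1}\le|\kappa_v|\le H$. An interval of length $1/N$ contains at most $H$ of the numbers $a_v$, and at most $H$ of the angles $\phi_v$.
\item[\bf(L)] $\langle w,\nn(\phi_v)\rangle\ge H^{-1}$ for $(v,w)\in L$.
\end{itemize}
To $\ell=(v,w)\in L$ we attach the line $y=a_\ell x+b_\ell$, where
\begin{equation}\label{eq:line}
a_\ell=a_v+d_\ell,\qquad d_\ell=\kappa_v^2\,t_w(\phi_v)/N,\qquad b_\ell=\kappa_v\,z_w(\phi_v).
\end{equation}
\end{definition}

Thus $L$ consists of narrow bundles of lines, and each bundle is a view of the same family $W$ from a different direction $\phi_v$. We have $|V|\lessapprox N$ and $|L|\lessapprox Tn$. When $z_w>0$ we have $\theta_w=\phi+\arctan t_w$ and $|w|=(1+t_w^2)^{1/2}/z_w$. So (W) and (V) imply the following spacing properties.
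\begin{itemize}
\item[\bf(S1)] For any $\phi$, a rectangle of size $\frac1{KM}\times\frac1K$ contains $\lesssim1$ of the points $(t_w(\phi),z_w(\phi))$ with $z_w(\phi)\sim1$.
\item[\bf(S2)] A rectangle of size $\frac1{\sigma T}\times\frac1{\sigma K}$ contains $\lessapprox1$ of the points $(a_\ell,b_\ell)$.
\end{itemize}

The main result of this section is the following.

\begin{proposition}\label{prop:bil}
Let $L_1,L_2\subset L$ satisfy $|a_\ell-a_{\ell'}|\ge1/H$ for all $\ell\in L_1$, $\ell'\in L_2$. Let $T/H\le|\Omega|\le HT$ and $|\alpha_\ell|,|\beta_{\ell'}|\le1$. Then
$$\sum_{\ell\in L_1}\sum_{\ell'\in L_2}\alpha_\ell\beta_{\ell'}\,e\Big(\Omega\,\frac{b_\ell-b_{\ell'}}{a_{\ell'}-a_\ell}\Big)\lessapprox\sigma^{1/2}T^2n.$$
\end{proposition}

The trivial bound is $T^2n^2$, and the large sieve gives $T^2n$. The extra factor $\sigma^{1/2}$ reflects the fact that $W$ cannot have additive structure from many directions at once. We make this precise first.

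\subsection{Counting quadruples}
For $\ww=(w_1,\dots,w_4)\in W^4$, write $z_i=z_{w_i}$ and $t_i=t_{w_i}$, and consider the following functions of $\phi$:
$$Z=z_1-z_2-z_3+z_4,\qquad U=t_1-t_2-t_3+t_4.$$
For $\Lambda\ge1$, we say that $\ww$ is {\em $\Lambda$-resonant} at $\phi$ if, at this point, the $z_i$ are positive and
$$z_i\sim1,\quad|t_1-t_2|\sim\frac1M,\quad|z_1-z_2|\sim1,\quad U\lesssim\frac1{KM},\quad Z\lesssim\frac\Lambda T,\quad|Z'|\le\frac\Lambda{KM}.$$
The constants and exponents implicit in this definition are arbitrary but fixed. For $\Lambda=1,2,4,\dots$, let $\cN(\Lambda)$ be the number of pairs $(\ww,v)$ such that $\ww$ is $\Lambda$-resonant at $\phi_v$ and, if $\Lambda>1$, also $|Z'(\phi_v)|>\Lambda/(2KM)$. Clearly $\cN(\Lambda)=0$ unless $\Lambda\lesssim KM$.

\begin{lemma}\label{lem:quad}
We have $\cN(1)\lesssim K^5T^{1/2}$, and $\cN(\Lambda)\lesssim K^5\Lambda(K+\Lambda)$ for $\Lambda\ge2$.
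\end{lemma}

\begin{proof}
Put $h=t_1-t_2$, $k=t_1-t_3$, $h^*=z_1-z_2$ and $k^*=z_1-z_3$. Then $t_4-t_1=U-h-k$, $z_2-z_4=k^*-Z$ and $z_3-z_4=h^*-Z$. We claim that wherever all $z_i\sim1$,
\begin{align}
-Z'&=hk^*+kh^*+\tO(|Z|+|U|),\label{eq:I1}\\
-U'&=2hk+\tO(|U|),\label{eq:I2}\\
Z''&=2hk(z_1+z_4)+\tO\big(|Z|+|Z'|+|U|(|h|+|k|+|U|)\big).\label{eq:I3}
\end{align}
Indeed, with signs $(+,-,-,+)$, formula \eqref{eq:ode} gives $-Z'=\sum\pm z_it_i$, $-U'=\sum\pm t_i^2$ and $Z''=Z+2\sum\pm z_it_i^2$. In each sum we may replace $t_i$ by $t_i-t_1$, at the cost of the stated error. This gives \eqref{eq:I1} and \eqref{eq:I2}. Up to the stated error, the last sum becomes
$$2z_4hk-h^2k^*-k^2h^*=hk(2z_4+h^*+k^*)-(h+k)(hk^*+kh^*).$$
Now \eqref{eq:I3} follows from \eqref{eq:I1} and $2z_4+h^*+k^*=z_1+z_4+Z$.

\step{Step 1. Quadruples which are resonant somewhere.}
Let $\Lambda\lesssim KM$ and $r>0$. We show that the number of $\ww$ with $|w_1-w_3|\le r$ which are $\Lambda$-resonant at some $\phi_0$ is
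\begin{equation}\label{eq:Q}
\lesssim K^4\Lambda(K+\Lambda)(1+Kr).
\end{equation}
Put $D=(K+\Lambda)/(KM)$. By \eqref{eq:I1}, $k(\phi_0)\lesssim D$. Let $I$ be the interval $|\phi-\phi_0|\le1/(KD)$; its length is at most $2T^{-1/6}$. By \eqref{eq:ode}, the estimates $z_i\sim1$, $|h^*|\sim1$, $|h|\sim1/M$ and $k\lesssim D$ persist on $I$. So on $I$ we have $U'\lesssim D/M+|U|$, and Gronwall's inequality gives $U\lesssim1/(KM)$. Next, \eqref{eq:I3} gives $Z''\lesssim D/M+|Z|+|Z'|$, and therefore
$$Z'\lesssim\frac\Lambda{KM},\qquad Z\lesssim\frac\Lambda T+\frac{\Lambda}{K(K+\Lambda)}\lesssim\min\Big(\frac1K,\frac\Lambda{KM}\Big)\qquad\text{on }I.$$

The interval $I$ contains a point of a fixed net of $O(KD)$ angles. We count, using (S1), the quadruples which satisfy these estimates at a given point of the net. There are $\lesssim K^2M$ choices for $w_1$, and then $\lesssim K^2$ for $w_2$. We have $k^*\lesssim r$, and by \eqref{eq:I1},
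$$k=-(h/h^*)k^*+\tO(\Lambda/(KM)),\qquad h/h^*\lesssim1/M.$$
This leaves $\lesssim\Lambda(1+Kr)$ choices for $w_3$. The bounds on $U$ and $Z$ then leave $\lesssim1$ choices for $w_4$. Multiplying gives \eqref{eq:Q}.

\step{Step 2. The case $\Lambda\ge2$.}
The function $Z$ is a rational function of $\tan(\phi/2)$ of bounded degree. So the set where $Z\lesssim\Lambda/T$ and $|Z'|>\Lambda/(2KM)$ is a union of $O(1)$ intervals, each of length $\lesssim KM/T=1/N$. By (V), each $\ww$ is counted for $\lesssim1$ values of $v$. Now apply \eqref{eq:Q} with $r=2H$.

\step{Step 3. The case $\Lambda=1$.}
Let $r=|w_1-w_3|$. At a resonant point we have $r\sim|k|+|k^*|$ and $hk^*+kh^*\lesssim1/(KM)$. Let $C_0$ be a large constant.

If $r\le\sigma^{-C_0}/K$, then $k^*\lesssim1/K$ and $k\lesssim1/(KM)$. So $v,w_1,w_2$ determine $w_3$ and $w_4$ up to $\lesssim1$ choices. These quadruples contribute $\lesssim NK^4M=TK^3\le K^5T^{1/2}$.

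If $r>\sigma^{-C_0}/K$, then $|k^*|\sim r$ and $|k|\sim r/M$. The main term in \eqref{eq:I3} has size $\sim r/M^2$. It dominates the error terms involving $Z$ and $U$, which are $\lesssim1/(KM^2)$. Hence $|Z'|+|Z''|\gtrsim r/M^2$. The set where this holds and $Z\lesssim1/T$ is a union of $O(1)$ intervals of length $\lesssim M(Tr)^{-1/2}$. It contains $\lesssim1+T^{1/2}K^{-1}r^{-1/2}$ of the angles $\phi_v$. By \eqref{eq:Q}, there are $\lesssim K^6r$ quadruples with $r$ in a given dyadic range. Multiplying and summing over $r$ gives $\lesssim K^6+K^5T^{1/2}\ll K^5T^{1/2}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:bil}}
We consider only those $v$ which occur in $L_1$.

\step{Step 1. Simplifying the phase.}
For $\ell=(v,w)\in L_1$ and $\ell'\in L_2$, put $s=s(v,\ell')=1/(a_{\ell'}-a_v)$. Since $d_\ell\lessapprox1/N$, we have $\frac13\le|s|\le2H$ and
$$\frac1{a_{\ell'}-a_\ell}=s+d_\ell s^2+O(H^CN^{-2}).$$
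By \eqref{eq:room}, dropping the error term changes the sum by $\lessapprox(Tn)^2TN^{-2}\le T^{-1/18}T^2n$, which is acceptable. For $X\in\R^3$ set
$$\Phi(X;s,b)=e\big(\Omega(X_1s+(X_2-bX_3)s^2)\big),\qquad X^\ell=(b_\ell,\ b_\ell d_\ell,\ d_\ell).$$
The simplified exponential equals $e(-\Omega b_{\ell'}s)\,\Phi(X^\ell;s,b_{\ell'})$, and the first factor depends only on $v$ and $\ell'$. Let $\Sigma$ denote the simplified sum.

\step{Step 2. A large sieve inequality.}
Define $\cK(X)=(1+T|X_2|)^{-1/2}$ if
\begin{equation}\label{eq:supp}
|X_3|\le(\sigma T)^{-1}\quad\text{and}\quad|X_1|\le\sigma^{-2}(T^{-1}+|X_2|),
\end{equation}
and $\cK(X)=0$ otherwise. Fix $v$ and let $\delta\in\{\sigma,1\}$. Let $(X^j)$ be a finite family with $X^j_1,X^j_2\lessapprox\delta$ and $X^j_3\lessapprox\delta K/T$, and let $|c_j|\le1$. We claim that
\begin{equation}\label{eq:sieve}
\sum_{\ell'\in L_2}\Big|\sum_jc_j\Phi(X^j;s,b_{\ell'})\Big|^2\lessapprox\delta^2TK\sum_{j,j'}\big(\cK(X^j-X^{j'})+T^{-20}\big).
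\end{equation}

By (S2), a rectangle of size $\frac1{\delta T}\times\frac1{\delta K}$ contains $\lessapprox1$ of the points $(s,b_{\ell'})$. On each such rectangle we apply the Sobolev inequality. The normalized derivatives $(\delta T)^{-1}\partial_s$ and $(\delta K)^{-1}\partial_b$, and their product, multiply $\Phi(X^j;s,b)$ by polynomials in $s,b$ of bounded degree with coefficients $\lessapprox1$. Insert a smooth majorant supported where $\frac14\le|s|\le3H$ and $b\lessapprox1$, and expand the square. The left side of \eqref{eq:sieve} is then $\lessapprox\delta^2TK$ times a sum over $j,j'$ of integrals
$$\iint A_{j,j'}(s,b)\,\Phi(X;s,b)\,ds\,db,\qquad X=X^j-X^{j'},$$
in which each derivative of $A_{j,j'}$ is $\lessapprox1$.

If the first condition in \eqref{eq:supp} fails, each integration by parts in $b$ gains a factor $\lessapprox\sigma$. If the first holds and the second fails, then $X_2-bX_3\lessapprox\sigma|X_1|$. In that case the $s$-derivative of the phase has size $\asymp|\Omega X_1|\ge\sigma^{-2}/H$, and we integrate by parts in $s$. In both cases the integral is $O(T^{-20})$. If \eqref{eq:supp} holds, the second derivative test shows that the $s$-integral is $\lessapprox\min(1,|T(X_2-bX_3)|^{-1/2})$. Integrating over $b$ gives $\lessapprox(1+T|X_2|)^{-1/2}$. This proves \eqref{eq:sieve}.

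\step{Step 3. Differencing.}
Divide the $(d,b)$-plane into {\em tiles} of size $(\sigma K/T)\times\sigma$, indexed by $\Z^2$ in the obvious way. Partition the tiles into {\em chains}, with index sets of the form $\{(i+2m,j+2m):0\le m<1/\sigma\}$. If $(d_1,b_1)$ and $(d_2,b_2)$ lie in different tiles of one chain, then
\begin{equation}\label{eq:trans}
\sigma K/T\le|d_1-d_2|\le2K/T,\qquad\sigma\le|b_1-b_2|\le2.
\end{equation}
For each $v$, the points $(d_\ell,b_\ell)$ with $\ell=(v,w)\in L_1$ meet $\lessapprox M/\sigma$ chains. So there are $\lessapprox T/(\sigma K)$ relevant pairs ($v$, chain). Apply Cauchy--Schwarz to the sum over these pairs and over $\ell'$, and expand the square of the sum over each chain. This gives
$$|\Sigma|^2\lessapprox\frac T{\sigma K}\cdot Tn\cdot(\Sigma_1+|\Sigma_2|),$$
where $\Sigma_1$ collects the pairs of lines in the same tile, and $\Sigma_2$ the pairs in different tiles of the same chain. It remains to prove that
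\begin{equation}\label{eq:goal}
\Sigma_1,\ \Sigma_2\lessapprox\sigma^2T^2Kn.
\end{equation}

\step{Step 4. Lines in the same tile.}
Fix $v$, a tile, and a line $\ell_0$ in it. Apply \eqref{eq:sieve} with $\delta=\sigma$ to the vectors $X^\ell-X^{\ell_0}$. If $\cK(X^{\ell_1}-X^{\ell_2})\ne0$, then $|a_{\ell_1}-a_{\ell_2}|\le1/(\sigma T)$ and $|b_{\ell_1}-b_{\ell_2}|\lessapprox\sigma^{-2}/N\le1/K$. By (S2), each $\ell_1$ has $\lessapprox1$ such partners. Hence $\Sigma_1\lessapprox\sigma^2TK|L_1|$, as required.

\step{Step 5. Lines in different tiles.}
For each $v$, let $\pi=(\ell_1,\ell_2)$ run over the pairs occurring in $\Sigma_2$, and put $X^\pi=X^{\ell_1}-X^{\ell_2}$. By Cauchy--Schwarz in $(v,\ell')$ and \eqref{eq:sieve} with $\delta=1$,
$$|\Sigma_2|^2\lessapprox N\cdot Tn\cdot TK\,(1+\mathcal R)=\frac{T^3n}M(1+\mathcal R),\qquad\mathcal R=\sum_v\sum_{\pi,\pi'}\cK(X^\pi-X^{\pi'}).$$
Two pairs $\pi,\pi'$ determine a quadruple $\ww$, and by \eqref{eq:ode} and \eqref{eq:line},
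$$X^\pi-X^{\pi'}=\big(\kappa_vZ,\ -\kappa_v^3Z'/N,\ \kappa_v^2U/N\big)\quad\text{evaluated at }\phi_v.$$
Let $\Lambda\ge1$ be the least power of two with $|Z'(\phi_v)|\le\Lambda/(KM)$. If $\cK(X^\pi-X^{\pi'})\ne0$, then this value is $\lesssim\Lambda^{-1/2}$, and by \eqref{eq:supp} and \eqref{eq:trans}, $\ww$ is $\Lambda$-resonant at $\phi_v$. Lemma \ref{lem:quad} now gives
$$\mathcal R\lesssim K^5T^{1/2}+K^5(KM)^{3/2}=TK^3M\Big(\frac{K^2}{T^{1/2}M}+\frac{K^{7/2}M^{1/2}}T\Big).$$
Since $\nu<\frac5{18}$, both terms in parentheses are negative powers of $T$. So for $\eps$ small enough, $1+\mathcal R\ll\sigma^7TK^3M=\sigma^4TK^2nM$. This proves \eqref{eq:goal} and the proposition.\qed

\subsection{Sums of strips}
A {\em strip sum} over an $H$-configuration is a function
$$F(x,y)=\sum_{\ell\in L}\Psi_\ell\big(x,\,T(y-a_\ell x-b_\ell)\big),$$
where each $\Psi_\ell$ is smooth and supported in $[-H,H]^2$, with
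$$\|\partial^\alpha\Psi_\ell\|_\infty\ll_\alpha H^{1+|\alpha|},\qquad\sup_x\Big|\int\Psi_\ell(x,t)\,dt\Big|\le H/T.$$
For $|\alpha|\le2$, the function $T^{-|\alpha|}\partial^\alpha F$ is again a strip sum, with $H$ replaced by $H^C$.

\begin{proposition}\label{prop:strips}
A strip sum satisfies $\|F\|_2^2\lessapprox n$. If $T/H\le|\Omega|\le HT$, then
$$\iint e(\Omega x)\,|F(x,y)|^2\,dx\,dy\lessapprox\sigma^{1/2}n.$$
\end{proposition}

\begin{proof}
Let $\mathcal I$ be the contribution of a pair $\ell,\ell'$ to the integral, where we also allow $\Omega=0$. Put $\Delta=a_{\ell'}-a_\ell$. Then
\begin{equation}\label{eq:J1}
\mathcal I=\frac1T\iint e(\Omega x)\,\Psi_\ell(x,t)\,\overline{\Psi_{\ell'}}\big(x,\,t-T\Delta x+T(b_\ell-b_{\ell'})\big)\,dx\,dt.
\end{equation}
If $\Delta\ne0$, put $x_0=(b_\ell-b_{\ell'})/\Delta$ and substitute $x=x_0+(t-t')/(T\Delta)$. This gives
\begin{equation}\label{eq:J2}
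\mathcal I=\frac{e(\Omega x_0)}{T^2|\Delta|}\iint e\Big(\Omega\,\frac{t-t'}{T\Delta}\Big)\Psi_\ell(x,t)\,\overline{\Psi_{\ell'}}(x,t')\,dt\,dt'.
\end{equation}

Suppose $\Omega=0$. Replacing $x$ by $x_0$ in \eqref{eq:J2} changes the integral by $\lessapprox1/(T|\Delta|)$, and the resulting integral is $\lessapprox T^{-2}$. Together with \eqref{eq:J1}, this gives $\mathcal I\lessapprox T^{-1}(1+T|\Delta|)^{-2}$. Also $\mathcal I=0$ unless $b_\ell-b_{\ell'}\lessapprox|\Delta|+1/T$. By (S2), for fixed $\ell$ there are $\lessapprox m(1+mK/T)$ such lines $\ell'$ with $1+T|\Delta|\le m$. Summing over dyadic $m\ll T$ gives $\|F\|_2^2\lessapprox|L|/T\lessapprox n$.

Now suppose $T/H\le|\Omega|\le HT$. Cut the range of slopes into intervals of length $H^{-4}$. If $a_\ell$ and $a_{\ell'}$ lie in equal or adjacent intervals, each integration by parts in $x$ in \eqref{eq:J1} gains a factor $O(1/H)$, so $\mathcal I\ll T^{-20}$.

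For any other pair of intervals we separate the variables in \eqref{eq:J2}. Let $\zeta$ be a cutoff equal to $1$ on $[-1,1]$, and write
$$\Psi_\ell=\int_{\R^2}\widehat\Psi_\ell(\xi)\,\Psi^\xi\,d\xi,\qquad\Psi^\xi(x,t)=\zeta(x/H)\,\zeta(t/H)\,e(\xi_1x+\xi_2t).$$
Here $\widehat\Psi_\ell(\xi)\lessapprox(1+|\xi|)^{-10}$, uniformly in $\ell$. With $\Psi^\xi,\Psi^{\xi'}$ in place of $\Psi_\ell,\Psi_{\ell'}$, the quantity $T^2e(-\Omega x_0)\mathcal I$ is a single smooth function of $(a_\ell,b_\ell,a_{\ell'},b_{\ell'})$. In the region where these variables are $\lessapprox1$ and $|\Delta|\ge H^{-4}/2$, its derivatives of order at most $5$ are $\lessapprox(1+|\xi|+|\xi'|)^5$. Multiply it by a cutoff and apply Fourier inversion on $\R^4$. This expresses $T^2\sum\mathcal I$ as a superposition, of total mass $\lessapprox1$, of sums of the kind treated in Proposition \ref{prop:bil}. Apply that proposition with $H^4$ in place of $H$.
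\end{proof}

\section{A bound $O(R^{\frac43-\eta})$}\label{sec:proof}

In this section we prove Theorem \ref{thm:main}. Its statement is invariant under linear changes of coordinates. So we may assume that $\Gamma$ has a subgroup $\Gamma'\subset\SL_2(\cO)$ of finite index with $\sum_{\tau\ne\mathrm{id}}\lambda_\tau<\frac5{31}$. Since $\nu/(2-\nu)=\frac5{31}$ at $\nu=\frac5{18}$, we can fix $\nu\in(\frac14,\frac5{18})$ and $\lambda'$ with
\begin{equation}\label{eq:nu}
\sum_{\tau\ne\mathrm{id}}\lambda_\tau<\lambda'<\frac\nu{2-\nu}.
\end{equation}

\subsection{Renormalizing narrow sectors}
Let $N$ be a large real number and $H\ge2$. Put $\theta_j=2\pi j/\lceil N\rceil$. Take a partition of unity $(\chi_j)$ on the circle, with $\chi_j$ supported within $O(1/N)$ of $\theta_j$ and $\chi_j^{(m)}\ll_mN^m$. Call $j$ {\em good} if $\Gamma$ contains an element
\begin{equation}\label{eq:gamma}
\gamma_j=k_{\theta_j}\operatorname{diag}(N^{1/2},N^{-1/2})\,h_j\qquad\text{with }\|h_j\|\le H,
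\end{equation}
and fix one such element for each good $j$. We call this the {\em $(N,H)$-partition}.

\begin{lemma}\label{lem:part}
\begin{itemize}
\item[(a)] All but $O(N/H)$ indices are good.
\item[(b)] Each $\gamma\in\Gamma$ equals $\gamma_j$ for $\lessapprox1$ indices $j$.
\item[(c)] If the lines spanned by $h_j^{\top}\ee_1$ and $h_{j'}^{\top}\ee_1$ make an angle at most $\alpha$, where $\alpha\ge1/N$, then $\|\gamma_j\gamma_{j'}^{-1}\|\lessapprox N\alpha$. In particular, an arc of length $1/N$ contains $\lessapprox1$ of the directions of the vectors $h_j^{\top}\ee_1$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $Y^*$ be a union of discrete orbits, one for each cusp. By reduction theory,
$$\min_{\gamma\in\Gamma}\|g\gamma\|\ll1+\max_{u\in Y^*}|gu|^{-1}\qquad(g\in G).$$
In proving (a) we may assume that $H$ is large. If $j$ is not good, there is then $u\in Y^*$ with $|u|\ll N^{1/2}/H$ and $\langle u,\nn'(\theta_j)\rangle\ll N^{-1/2}/H$. Each such $u$ accounts for $O(N^{1/2}/(H|u|))$ indices. Summing over $u$ gives $O(N/H^2)$.

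If $\gamma_j=\gamma$, then $\|\gamma\|\ge N^{1/2}/H$ and $|\gamma^\top\nn'(\theta_j)|\le HN^{-1/2}$. This confines $\theta_j$ to two arcs of length $O(H^2/N)$, proving (b).

For (c), the upper right entry of $h_jh_{j'}^{-1}$ is $\pm\det(h_j^\top\ee_1,h_{j'}^\top\ee_1)$, which has absolute value at most $H^2\alpha$. Conjugation by the diagonal matrix in \eqref{eq:gamma} multiplies this entry by $N$ and does not enlarge the others. The last assertion follows from this bound and (b).
\end{proof}

\subsection{Cancellation in thin shells}
Let $\rho$ be a positive $C^2$ function on the circle, and put $\cG(u)=|u|/\rho(\theta_u)$. Let $\psi$ be a smooth function supported in $[-1,1]$ with $\int\psi=0$.

\begin{theorem}\label{thm:shell}
There is $\eta_0=\eta_0(\Gamma)>0$ with the following property. Suppose $T\geq2$ and $T^{\frac32-\eta_0}\le R\le T^{\frac32+\eta_0}$. Let $\chi$ be a function on the circle with $\chi^{(m)}\ll_mT^{m/2}$ for all $m\geq0$, and let
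$$f(u)=\chi(\theta_u)\,\psi\big(T(1-\cG(u)/R)\big).$$
Then $\cE(f)\ll RT^{\frac12-\eta_0}$. If $\KK=\Q$, the constant $\eta_0$ is absolute.
\end{theorem}

\begin{proof}
We may assume that $T$ is large. Let $c$ be given by Lemma \ref{lem:grid}. We use the parameters \eqref{eq:par}, together with $H_i=T^{\eps_i}$ for $i=1,2,3$. The exponents are chosen in the order
$$\eps,\quad\eps_3,\quad\eps_2,\quad\eps_1,\quad\eta_0,$$
each small enough in terms of $\nu,\lambda',c$ and the preceding ones. If $\KK=\Q$, all these choices can be made absolute. Call a quantity {\em negligible} if it is $O(RT^{\frac12-\eta_0})$. Put $N_1=nKM$, so that $T^{11/20}\le N_1\le T^{11/18}$ and $N_1N=Tn$.

\step{Step 1. A well-spaced family of tangent lines.}
Take the $(N_1,H_1)$-partition. In Steps 1 and 2 the symbol $\lessapprox$ refers to $H_1$. For good $j$ put $\xi_j=\nabla\cG(\nn(\theta_j))$ and $w_j=N_1^{-1/2}\gamma_j^\top\xi_j$. By Euler's identity, $\langle\xi_j,\nn(\theta_j)\rangle=\cG(\nn(\theta_j))\asymp1$. Hence
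\begin{equation}\label{eq:w}
w_j=\cG(\nn(\theta_j))\,h_j^\top\ee_1+O(H_1/N_1).
\end{equation}

Call $j,j'$ {\em neighbors} if $w_j$ and $w_{j'}$ lie in a common polar rectangle of the size specified in (W). Let $j,j'$ be neighbors and put $\gamma=\gamma_j\gamma_{j'}^{-1}$. Then $|w_j-w_{j'}|\lessapprox1/(\sigma K)$, and $\|\gamma\|\lessapprox n/\sigma$ by Lemma \ref{lem:part}(c). Put $p=h_{j'}^{-1}\ee_1$, so that $\langle p,w_{j'}\rangle=\cG(\nn(\theta_{j'}))$. The vector $\gamma\nn(\theta_{j'})=N_1^{-1/2}\gamma_jp$ is at distance $\lessapprox1/N_1$ from the line $\R\nn(\theta_j)$, and its inner product with $\xi_j$ is $\langle p,w_j\rangle$. Therefore
\begin{equation}\label{eq:crowd}
\cG(\gamma\nn(\theta_{j'}))-\cG(\nn(\theta_{j'}))\lessapprox1/(\sigma K).
\end{equation}

Now fix $\gamma$ with $\|\gamma\|\ge D_0$, where $D_0$ is a large constant depending on $\rho$. Condition \eqref{eq:crowd} places $\theta_{j'}$ in one of four arcs on which $|\gamma\nn(\theta)|\asymp1$. On these arcs $|\gamma\nn'|\asymp\|\gamma\|$ and $\det(\gamma\nn,\gamma\nn')=1$, so $\gamma\nn'=t\,\gamma\nn+O(1)$ with $|t|\asymp\|\gamma\|$. By Euler's identity, the derivative of $\cG(\gamma\nn(\theta))-\cG(\nn(\theta))$ has size $\asymp\|\gamma\|$ there. So \eqref{eq:crowd} holds for $\lessapprox1+N_1/(\sigma K\|\gamma\|)$ indices $j'$. Summing over $\gamma$, the number of $j'$ having a neighbor with $\|\gamma\|\ge D_0$ is
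$$\lessapprox\frac{n^2}{\sigma^2}+\frac{N_1n}{\sigma^2K}\ll\sigma N_1.$$

Delete these indices and those which are not good. We have deleted $O(N_1/H_1)$ indices in all. Let $W$ be the family of the remaining vectors $w_j$; from now on $j$ runs over the remaining indices. By Lemma \ref{lem:part}(b), each has $\lessapprox1$ neighbors. So (W) holds with $H=H_1^C$.

\step{Step 2. Straightening the shell.}
Let
$$f_1(u)=\sum_j(\chi\chi_j)(\theta_u)\,\psi\big(T(1-\langle u,\xi_j\rangle/R)\big).$$
On the support of $\chi_j$, the function $\cG(\nn(\theta))-\langle\nn(\theta),\xi_j\rangle$ and its first two derivatives are $O(N_1^{-2})$, $O(N_1^{-1})$ and $O(1)$, respectively. The deleted arcs have total length $O(1/H_1)$. Hence
$$\|f-f_1\|_{T,T}\ll RT^{-1/2}\big(H_1^{-1/2}+TN_1^{-2}\big),$$
and $\cE(f-f_1)$ is negligible by Proposition \ref{prop:sob}.

Compose the $j$-th term of $f_1$ with $\gamma_j$. By \eqref{eq:E}, we get $\cE(f_1)=\cE(F_1(\cdot/R_1))$, where $R_1=RN_1^{-1/2}$ and
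$$F_1(p)=\sum_jA_j(p)\,\psi\big(T(1-\langle p,w_j\rangle)\big),\qquad A_j(p)=(\chi\chi_j)(\theta_{\gamma_jp}).$$
If $h_jp=(x,y)$, then on the support of $A_j$ we have $x>0$, $|y|\ll x$ and $\theta_{\gamma_jp}=\theta_j+\arctan(y/(N_1x))$. So $A_j$ is homogeneous of degree zero, its derivatives of order $m$ on the unit circle are $O_m(H_1^{Cm})$, and $\langle p,w_j\rangle\approx|p|$ on its support.

\step{Step 3. A second renormalization.}
Take the $(N,H_2)$-partition, and denote its data by $\theta_v,\chi_v,\gamma_v,h_v$. Let $\chi_*$ be the sum of the $\chi_v$ over the indices which are not good, regarded as a function of $\theta_p$.

The $j$-th term of $\chi_*F_1$ is supported on a set of area $O(H_1^C/(TH_2))$. If the lines spanned by $w_j$ and $w_{j'}$ make an angle $\alpha$, the corresponding supports overlap in area $O(H_1^CT^{-2}/\alpha)$. By \eqref{eq:w} and Lemma \ref{lem:part}(c), using the first bound for $\alpha\le1/N_1$ and the second otherwise,
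$$\|\chi_*F_1\|^2_{T,T}\ll H_1^C\,\frac{N_1}T\Big(\frac1{H_2}+\frac{N_1\log T}T\Big).$$
Dilation by $R_1$ multiplies the norm by $R_1$. So by Proposition \ref{prop:sob}, the contribution of $\chi_*F_1$ is negligible.

From now on $\lessapprox$ refers to $H_2$. For each good $v$ we compose the term $\chi_vF_1$ with $\gamma_v$. We are left with $\cE(F(\cdot/R_2))$, where $R_2=R(Tn)^{-1/2}$ and
$$F(p)=\sum_{\ell\in L}A_\ell(p)\,\psi\big(T(1-\langle p,w_\ell\rangle)\big).$$
Here, for $\ell=(v,w_j)$,
$$A_\ell(p)=\chi_v(\theta_{\gamma_vp})A_j(\gamma_vp),\qquad w_\ell=N^{-1/2}\gamma_v^\top w_j,$$
and $L$ is the set of pairs with $A_\ell\not\equiv0$. The pair $A_\ell,w_\ell$ has the properties listed at the end of Step 2, with $H_2$ in place of $H_1$.

The radial Mellin transform of the $\ell$-th term of $F(\cdot/R_2)$ is
$$R_2^{2s}A_\ell(\nn(\theta))\,\langle\nn(\theta),w_\ell\rangle^{-2s}\int_0^\infty\psi(T(1-r))\,r^{2s-1}dr.$$
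The integral is $O(T^{-2})$ because $\int\psi=0$. By \eqref{eq:mu}, $\cM_i(F(\cdot/R_2))\lessapprox|L|R_2^2T^{-2}\ll R^2T^{-2}$, which is negligible. So it remains to bound $\sum_{u\in Y}F(u/R_2)$.

\step{Step 4. The function $F$ is a strip sum.}
Split the good indices $v$ into two classes according to which column of $\gamma_v$ is longer. We treat the class $V$ on which $|\gamma_v\ee_2|\ge|\gamma_v\ee_1|$, and keep the letters $F$ and $L$ for its contribution. The other class is treated in the same way after rotating the $p$-plane by a right angle, which preserves $\Z^2$.

Since $\det\gamma_v=1$, we can write
$$\gamma_v\ee_2=N^{1/2}\kappa_v^{-1}\nn(\phi_v),\qquad\gamma_v\ee_1=-a_v\gamma_v\ee_2-N^{-1/2}\kappa_v\nn'(\phi_v),$$
with $|a_v|\le1$, $|\kappa_v|\approx1$ and $\phi_v-\theta_v\lessapprox1/N$. The vector $(-a_v,1)$ is proportional to $\gamma_v^\top\nn(\phi_v)$, whose direction differs from that of $h_v^\top\ee_1$ by $\lessapprox1/N$. So (V) holds with $H=H_2^C$, by Lemma \ref{lem:part}(c). Condition (L) holds because, for $(v,w_j)\in L$, the support of $\chi_v$ meets the angular support of $A_j$.

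With $a_\ell,b_\ell$ as in \eqref{eq:line}, a direct computation gives $\langle(x,y),w_\ell\rangle=(y-a_\ell x)/b_\ell$. Thus $F$ is a strip sum over an $H_2^C$-configuration, with
$$\Psi_\ell(x,t)=A_\ell(x,\,a_\ell x+b_\ell+t/T)\,\psi(-t/b_\ell).$$

\step{Step 5. Sampling on the orbit.}
The function $F(\cdot/R_2)$ is supported in a ball $B(0,X)$ with $X=H_2^CR_2$. The set $Y$ is a finite union of $\Gamma'$-orbits. Fix one of them, $Y'$, and put $P=R_2^{-1}(Y'\cap B(0,X))$. We must show that $\sum_{p\in P}F(p)$ is negligible.

Note that $R_2^2/T^2=R^2/(T^3n)\le T^{-1/5}$. By Lemma \ref{lem:pairs}, there are $\lessapprox R_2^2T^{-1/5}$ pairs of distinct points of $P$ at distance at most $2/T$. Divide the plane into squares of side $1/T$, apply Cauchy--Schwarz to the sum over squares, and use the Sobolev inequality on each square. For every $P'\subset P$ and every smooth compactly supported $\Xi$, this gives
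\begin{equation}\label{eq:sample}
\sum_{p\in P'}|\Xi(p)|\lessapprox\big(|P'|+R_2^2T^{-1/5}\big)^{1/2}\,T\max_{|\alpha|\le2}T^{-|\alpha|}\|\partial^\alpha\Xi\|_2.
\end{equation}
Since $R_2Tn^{1/2}=RT^{1/2}$, the first part of Proposition \ref{prop:strips} yields
\begin{equation}\label{eq:crit}
\sum_{p\in P'}|F(p)|\lessapprox RT^{1/2}\big(|P'|R_2^{-2}+T^{-1/5}\big)^{1/2}.
\end{equation}

\step{Step 6. Using the grid.}
Let $J=\lceil H_3\rceil$ and $Q=T/(JR_2)$. Then $X=T^{1-\nu/2+O(\eps)}$ and $Q=T^{\nu/2+O(\eps)}$, so $Q\ge X^{\lambda'}$ by \eqref{eq:nu}. Take $q$ from Lemma \ref{lem:grid}, and set
$$\omega=qR_2\asymp T/J,\qquad\mathcal D(x,y)=\frac1J\sum_{k=1}^Je(k\omega x).$$
Then $|\mathcal D|\le1$ everywhere, and $\mathcal D(p)=1+O(JX^{-c})$ for all but $O(X^{2-c})$ points $p\in P$. By \eqref{eq:crit},
$$\sum_{p\in P}|(1-\mathcal D(p))F(p)|\lessapprox RT^{1/2}\big(JX^{-c}+X^{-c/2}+T^{-1/10}\big),$$
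which is negligible.

Finally we apply \eqref{eq:sample} to $\Xi=\mathcal DF$. For $|\alpha|\le2$, the function $T^{-|\alpha|}\partial^\alpha\Xi$ is a sum of $O(1)$ functions
$$\frac1J\sum_{k=1}^Jc_k\,e(k\omega x)\,F^*(x,y),$$
where $c_k\ll1$ and $F^*$ is a strip sum. Expand the square of the $L^2$ norm of such a function. The diagonal terms contribute $O(H_2^Cn/J)$, by the first part of Proposition \ref{prop:strips}. The other terms have frequencies $\Omega=(k-k')\omega$ with $T/J\ll|\Omega|\ll T$. They contribute $O(H_3^C\sigma^{1/2}n)$, by the second part with $H=H_3^2$. Hence
$$\sum_{p\in P}|\mathcal D(p)F(p)|\ll RT^{1/2}\big(H_2^CH_3^{-1/2}+H_3^C\sigma^{1/4}\big).$$
This is negligible by our choice of exponents, and the proof is complete.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
A ray from the origin contains at most one point of $Y$, so we may assume that $S$ is a single set \eqref{eq:shape}. In this subsection $T$ and $N$ run over powers of two. Let $\iota_N$ be the convolution of the indicator function of $I$ with a non-negative bump function of integral one at scale $1/N$. Then $\iota_{2N}-\iota_N$ is supported within $O(1/N)$ of the endpoints of $I$.

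\step{Step 1. The constants $c_i$.}
Let $\zeta\ge0$ be a nonzero bump function supported in $(1,2)$, and put
$$f_X(u)=(\iota_{2N}-\iota_N)(\theta_u)\,\zeta(\cG(u)/X).$$
For $X\asymp N$ we have $\sum_{u\in Y}f_X(u)\ll N$ by the bound for sectors, and $\cE(f_X)\ll N$ by Proposition \ref{prop:sob} with $T=1$. By \eqref{eq:mu} this means
$$\sum_iX^{2s_i}\,\mu_i\big((\iota_{2N}-\iota_N)\rho^{2s_i}\big)\int_0^\infty\zeta(r)\,r^{2s_i-1}dr\ll N.$$
Take $X=N,2N,4N,\dots$, with as many values as there are poles, and invert the resulting Vandermonde matrix. This gives $\mu_i((\iota_{2N}-\iota_N)\rho^{2s_i})\ll N^{1-2s_i}$. Since $s_i>\frac12$, there are constants $c_i$ with
\begin{equation}\label{eq:ci}
\mu_i(\iota_N\rho^{2s_i})=2s_ic_i+O(N^{1-2s_i}).
\end{equation}

\step{Step 2. Smoothing.}
We may assume $\eta_0\le\frac1{10}$. Put $\eta=\eta_0/10$, and choose powers of two $T_0\asymp R^{\frac23+\eta}$ and $N_0\asymp R$. Let $\beta$ be a smooth non-decreasing function which vanishes on $(-\infty,-1]$ and satisfies $\beta(t)+\beta(-t)=1$. Set $X_1=R(1\pm2/T_0)$, $X_2=\frac R2(1\mp2/T_0)$ and
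$$f^\pm(u)=\iota_{N_0}(\theta_u)\Big[\beta\big(T_0(1-\cG(u)/X_1)\big)-\beta\big(T_0(1-\cG(u)/X_2)\big)\Big].$$
Replacing the indicator function of $I$ by $\iota_{N_0}$ affects $O(R)$ points. Hence
$$\sum_{u\in Y}f^-(u)-O(R)\ \le\ |Y\cap R\cdot S|-|Y\cap\tfrac R2\cdot S|\ \le\ \sum_{u\in Y}f^+(u)+O(R).$$
By \eqref{eq:mu} and \eqref{eq:ci},
$$\cM_i(f^\pm)=c_i\big(R^{2s_i}-(R/2)^{2s_i}\big)+O(R^2/T_0+R).$$
So it suffices to prove $\cE(f^\pm)\ll R^{\frac43-\eta}$. The theorem then follows by summing over $R,R/2,R/4,\dots$.

\step{Step 3. Combining bounds.}
The function $\psi(t)=\beta(2t)-\beta(t)$ is odd and supported in $[-1,1]$. By telescoping, the bracket in the definition of $f^\pm$ is a sum of functions $\pm\psi(T(1-\cG/X))$, with $2\le T<T_0$ and $X\in\{X_1,X_2\}$, and of the same bracket with $T_0$ replaced by $2$. The last piece is estimated like the terms with $T=2$. For each $T$ choose a power of two $N(T)\asymp T^{1/2}$, and write
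$$\iota_{N_0}=\iota_{N(T)}+\sum_{N(T)\le N<N_0}(\iota_{2N}-\iota_N).$$

By Proposition \ref{prop:sob} with parameters $T$ and $\max(T,N)$, the piece containing $\iota_{2N}-\iota_N$ contributes
$$\ll(T\max(T,N))^{1/2}\cdot R(TN)^{-1/2}\ll RT^{1/4}.$$
All these pieces together contribute $O(R^{5/4})$.

By the same proposition, the piece containing $\iota_{N(T)}$ contributes $O(RT^{1/2})$. The sum of these bounds over $T\le R^{\frac23-2\eta}$ is $O(R^{\frac43-\eta})$. For $R^{\frac23-2\eta}<T<T_0$ we use Theorem \ref{thm:shell} instead, and these terms add up to $O(RT_0^{\frac12-\eta_0})=O(R^{\frac43-\eta})$. This completes the proof.\qed

\appendix
\section{Conjugate exponents and Lyapunov exponents}

Let $\Gamma'\subset G$ be a lattice, let $\varrho:\Gamma'\to G$ be a homomorphism, and let $\varphi:\Hyp\to\Hyp$ be a Lipschitz map with $\varphi(\gamma z)=\varrho(\gamma)\varphi(z)$. Write $d$ for the hyperbolic distance and $o=\sqrt{-1}$, so that $d(o,go)=2\log\|g\|$. By Kingman's theorem and ergodicity of the geodesic flow, there is a constant $\lambda$ such that
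$$d\big(\varphi(z(0)),\varphi(z(t))\big)/t\to\lambda$$
along almost every unit speed geodesic $z(t)$. This constant is the Lyapunov exponent of $\varrho$, normalized so that the inclusion $\Gamma'\subset G$ has exponent $1$. Large deviation estimates like the next one are well known for random matrix products; compare \cite{DD}. We prove the version we use.

\begin{proposition}\label{prop:ld}
For every $\lambda'>\lambda$ there is $c>0$ such that
$$|\{\gamma\in\Gamma':\|\gamma\|\le R,\ \|\varrho(\gamma)\|>R^{\lambda'}\}|\ll R^{2-c}.$$
\end{proposition}

\begin{proof}
Fix $\lambda''\in(\lambda,\lambda')$ and put $t=2\log R+1$. For large $R$, if $\gamma$ is counted then the unit disc around $\gamma o$ lies in
$$\mathcal B=\{z:d(o,z)\le t,\ d(\varphi(o),\varphi(z))\ge\lambda''t\}.$$
These discs have bounded overlap, so it is enough to show that $\mathcal B$ has area $O(e^{(1-c')t})$ for some $c'>0$.

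Let $\eps>0$ be small and let $A$ be large. Consider the random walk in which $z_0$ is uniform in the unit disc around $o$, and $z_{j+1}$ is uniform in the disc of radius $A$ around $z_j$. Call a step {\em bad} if $d(\varphi(z_j),\varphi(z_{j+1}))>(\lambda+\eps)A$. Let $\cP$ be the transition operator on $L^2(\Gamma'\backslash\Hyp)$, where the area is normalized to be $1$. Let $\cP_b$ be the part of $\cP$ coming from bad steps.

We claim that $\|\cP_b\|\to0$ as $A\to\infty$. By the definition of $\lambda$, $\|\cP_b1\|_2\to0$. By the spectral gap, the norm $\delta_A$ of $\cP$ on functions of mean zero tends to $0$. If $f\ge0$ and $\|f\|_2=1$, then splitting $f$ at height $y$ gives
$$\|\cP_bf\|_2\le y\|\cP_b1\|_2+\|\cP(f\mathbf 1_{f>y})\|_2\le y\|\cP_b1\|_2+y^{-1}+\delta_A.$$
This proves the claim.

Let $m=\lceil t/(A-2)\rceil$. If fewer than $\eps m$ of the first $m$ steps are bad, then
$$d(\varphi(o),\varphi(z_m))\le mA(\lambda+O(\eps))+O(1)<\lambda''t,$$
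provided $\eps$ is small and $A,t$ are large. The law of $z_0$ has bounded density on $\Gamma'\backslash\Hyp$, so $z_m\in\mathcal B$ with probability $O(2^m\|\cP_b\|^{\eps m})$.

On the other hand, the density of $z_m$ is $\gg e^{-Am}$ at every $z$ with $d(o,z)\le t$. To see this, restrict $z_1,\dots,z_{m-1}$ to unit discs around equally spaced points on the geodesic from $o$ to $z$. A unit disc has area greater than $\pi$, and a disc of radius $A$ has area less than $\pi e^A$. Consequently, for $A$ large enough,
$$\operatorname{area}(\mathcal B)\ll\big(2e^A\|\cP_b\|^\eps\big)^m\le e^{(A-3)m}\ll e^{t(A-3)/(A-2)}.\qedhere$$
\end{proof}

Now let $\Gamma$ be the Veech group of a surface generating $W_D(6)$, with $D$ not a square. Let $\KK=\Q(\sqrt D)$ and let $\tau$ be its nontrivial automorphism. We use the following facts from \cite{Mc,Mo}; see also \cite[\S9]{We}. After conjugation, $\Gamma$ lies in a Hilbert modular group commensurable with $\SL_2(\cO)$. The map from $W_D(6)$ to the Hilbert modular surface lifts to $z\mapsto(z,\varphi(z))$, where $\varphi:\Hyp\to\Hyp$ is holomorphic and $\varphi(\gamma z)=\gamma^\tau\varphi(z)$. The Lyapunov exponent of $\gamma\mapsto\gamma^\tau$ is $\frac17$.

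By the Schwarz--Pick lemma, $\varphi$ is Lipschitz. Proposition \ref{prop:ld}, applied to $\Gamma'=\Gamma\cap\SL_2(\cO)$, gives $\lambda(\Gamma)\le\frac17$. This completes the proofs of Corollary \ref{cor:veech} and Theorem \ref{thm:sample}.

\end{document}
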